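\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Oscillatory motion\\ in piecewise-linear Fermi--Ulam models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle bouncing elastically between a fixed wall and a wall whose position is a piecewise-linear function of time. This is the setting of Ulam's problem on Fermi acceleration. We prove that, for every non-constant periodic motion of the wall, almost every orbit is oscillatory: its speed is unbounded, and yet it keeps returning close to its initial state. No arithmetical condition on the parameters is needed, and the unboundedness extends to non-periodic motions. For Ulam's sawtooth, with arbitrary parameters, we also show that the time-averaged energy of almost every orbit tends to infinity. The proofs rest on a strip map, on its translational symmetries, and on a rigidity property of its invariant sets.
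\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The motion of a fast particle between moving walls is one of the oldest test cases in the stability theory of near-integrable systems. At high energy the walls appear slow, and the product of the particle's speed and the walls' separation is an adiabatic invariant. One would like to know whether the small changes in this invariant can accumulate. Fermi \cite{Fermi} proposed repeated reflections from moving mirrors as a source of cosmic rays, and Ulam \cite{Ulam} reduced the mechanism to one dimension, with one wall at rest and the other oscillating periodically.

The outcome depends on the regularity of the oscillation. If it is sufficiently smooth, then Kolmogorov--Arnold--Moser (KAM) theory supplies invariant curves at arbitrarily high energy, and all orbits are bounded \cite{Pustylnikov,LaederichLevi}. For smooth quasi-periodic oscillations, the orbits whose speed tends to infinity have measure zero, for almost every choice of phases \cite{KunzeOrtega}.

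A jump in the velocity of the wall changes the picture. De Simoi and Dolgopyat \cite{DeSimoiDolgopyat} showed that, with one jump per period, the high-energy dynamics is governed by a sawtooth map, which is typically hyperbolic or elliptic. In the first case the escaping orbits have measure zero. In the second there are, generically, stable periodic orbits at arbitrarily high energy, and the escaping orbits may have infinite measure. For a class of dispersing walls the same authors used hyperbolicity to prove ergodicity, and deduced that almost every orbit is \textit{oscillatory}, meaning that its speed is unbounded but does not tend to infinity \cite{Dispersing}.

The wall in Ulam's own numerical experiment belongs to none of these classes. Its distance $\ell(t)$ from the fixed wall is a symmetric sawtooth,
\begin{equation}\label{eq:Sawtooth}
\ell(t)=A+\frac{B-A}{D}\,|t-D|\quad(0\leq t\leq 2D),
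\qquad \ell(t+2D)=\ell(t),\qquad 0<A<B.
\end{equation}
When $\ell$ is piecewise linear the dynamics is discontinuous and parabolic, so that neither KAM theory nor hyperbolic theory applies. In this paper we address Ulam's question for the whole of this class.

\begin{problem}[Ulam]
Let the motion of the wall be periodic and piecewise linear. Does the energy of a typical particle grow without bound?
\end{problem}

The existing results concern resonant sawteeth. For Ulam's parameters, which have $B/A=2$, Zharnitsky \cite{Zharnitsky} found a family of orbits, of measure zero, whose speed grows linearly. Recently, Dong and Zhou \cite{DongZhou} treated the case in which $B/A$ is an integer. There the dynamics reduces to skew products over finite extensions of circle rotations, and they proved that the escaping orbits form a null set and that almost every orbit is recurrent. To our knowledge, the behaviour of a typical orbit has not been determined for any other sawtooth, nor for walls with more linear pieces.

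The main result of this work is that almost every orbit is recurrent and unbounded, for \textit{every} non-constant periodic piecewise-linear wall. Thus both the bounded and the escaping orbits have measure zero, whatever the number of pieces and the arithmetical nature of the parameters. Unboundedness does not even require periodicity. Under a commensurability condition, which all sawteeth (\ref{eq:Sawtooth}) satisfy, we prove further that the returns to low energy occupy a vanishing fraction of the time. So there is Fermi acceleration in the mean. These results are theorems A, B and C of section \ref{sec:MainTheorems}. They also cover a class of random walls.

Our use of a lattice symmetry follows that of Reeve-Black and Vivaldi \cite{ReeveBlackVivaldi} for discretised rotations. In their system the motion is exactly integrable outside thin strips, where it receives a kick. They accelerate the dynamics with a \textit{strip map}, adapted from polygonal outer billiards \cite{Schwartz}, and discard the orbits that pass too close to the corners. On the remaining \textit{regular domains} the return map commutes with a lattice of translations, so that asymptotic densities can be computed in a fundamental domain. Each step has a counterpart here. The motion is integrable between the corners of the graph of $\ell$. On regular domains, long iterates of the strip map commute with small translations in position. A lattice symmetry in momentum then converts the flux towards high energy into an integral over a torus.

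A further ingredient is needed to deal with invariant sets that are merely measurable. This is an inequality (proposition \ref{prop:Inequality}) which is a discrete-time analogue of the coefficient estimate in the recent proof of ergodicity of irrational triangular billiards \cite{OpenAI}. That proof builds on the work of Forni and Moll \cite{ForniMoll}. The pairing of a transverse length $h$ with a time of order $1/h$ is also taken from \cite{OpenAI}. The theorem on triangles does not apply to our system, where the phase space has infinite area and collisions act by shears. We give a self-contained argument, in which the two successive weak limits of \cite{OpenAI} are replaced by a logarithmic cut-off, the classical device for showing that a point has zero capacity in the plane.

The paper is organised as follows. In section \ref{sec:StripMap} we integrate the motion between corners and derive the strip map. In section \ref{sec:MainTheorems} we state the main theorems. In section \ref{sec:Regular} we place the strip map in a setting which includes its toral factors, and construct the regular domains. In section \ref{sec:Rigidity} we prove a rigidity property of invariant sets (proposition \ref{prop:Rigidity}), from which the main theorems are deduced in the last two sections.

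Several questions are left open. We obtain no rate of growth for the energy, and we do not decide for which walls the null set of escaping orbits is non-empty. Nor do we know whether the commensurability condition in theorem C can be removed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The integrable motion and the strip map}\label{sec:StripMap}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\ell:[0,\infty)\to\R$ be continuous, and affine between consecutive \textbf{nodes} $0=t_0<t_1<\cdots$. We write
$$
L(t)=2\ell(t),\qquad L_j=L(t_j),\qquad d_j=t_{j+1}-t_j,
$$
and we call $\ell$ a \textbf{wall} if there is a constant $c\in(0,1)$ such that
\begin{equation}\label{eq:Bounds}
c\leq L_j\leq 1/c,\qquad c\leq d_j\leq 1/c\qquad\text{for all } j.
\end{equation}
The slope need not change at a node, so the upper bound on $d_j$ is no restriction. Every positive, continuous, periodic function with finitely many linear pieces per period is a wall. A wall is determined by the sequence $(L_j,d_j)$, and we define
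\begin{equation}\label{eq:stau}
s_j=\frac{L_{j+1}-L_j}{d_j},
\hskip 30pt
\tau_j=\int_{t_j}^{t_{j+1}}\frac{dt}{L(t)^2}=\frac{d_j}{L_jL_{j+1}}.
\end{equation}
These quantities satisfy
\begin{equation}\label{eq:Parabolic}
s_j\tau_j=\frac{1}{L_j}-\frac{1}{L_{j+1}}.
\end{equation}

The particle has position $q\in[0,\ell(t)]$ and moves freely between collisions. Its velocity $\dot q$ changes to $-\dot q$ at $q=0$, and to $2\dot\ell-\dot q$ at $q=\ell$. The expression `almost every orbit' refers to Lebesgue measure on the initial states $(q,\dot q)$.

We remove the fixed wall by unfolding. Let a point $x\in[-L/2,L/2]$ move freely with velocity $v$, and, on reaching $x=\pm L/2$ at a time in $(t_j,t_{j+1})$, let it jump according to
\begin{equation}\label{eq:Jump}
(x,v)\mapsto(x\mp L,\,v\mp s_j).
\end{equation}
Since $s_j=2\dot\ell$, the function $q=|x|$ obeys both collision laws. The map $(x,v)\mapsto(q,\dot q)$ is two-to-one and locally area-preserving, and $|\dot q|=|v|$. So we may work with the unfolded system. We use the scaled co-ordinates
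$$
y=x/L\in I=[-\tfrac12,\tfrac12),\hskip 30pt p=Lv\in\R,
$$
for which $dy\,dp=dx\,dv$. The \textbf{strip map} $\Psi_j:(y,p)\mapsto(y',p')$ of the strip $I\times\R$ is defined by
\begin{equation}\label{eq:Psi_j}
J=p-s_jL_j\,y,\qquad y'\equiv y+\tau_jJ \pmod 1,\qquad p'=J+s_jL_{j+1}\,y'.
\end{equation}

\begin{proposition}\label{prop:StripMap}
The map $\Psi_j$ is an area-preserving bijection of $I\times\R$. Almost every orbit avoids the moving wall at all nodes. Such an orbit is defined for all $t\geq0$, the map $\Psi_j$ carries its state at time $t_j$ to its state at time $t_{j+1}$, and
\begin{equation}\label{eq:Variation}
|p(t)-p(t_j)|\leq |s_j|/c\leq c^{-3},\hskip 30pt t_j\leq t\leq t_{j+1}.
\end{equation}
\end{proposition}

\begin{proof}
Each of the three steps in (\ref{eq:Psi_j}) is an area-preserving bijection. On $(t_j,t_{j+1})$ put $J=Lv-s_jx$. During free motion we have $\dot J=0$ and $\dot y=J/L^2$. The jump (\ref{eq:Jump}) preserves $J$ and changes $y$ by $\mp1$. Hence $J$ is constant, there are finitely many collisions, and $y$ advances by $\tau_jJ$ modulo 1. Together with $p=J+s_jx$, this gives (\ref{eq:Psi_j}) and (\ref{eq:Variation}). Finally, the particle is at the moving wall at a node only if an iterate of its initial state lies on the line $y=-1/2$, and such states form a null set.
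\end{proof}

Thus $J$ is an exact integral between nodes, and it receives a kick wherever the slope changes. The formulae (\ref{eq:Psi_j}) hold at all energies.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Statement of the main theorems}\label{sec:MainTheorems}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An orbit is \textbf{unbounded} if $\limsup_{t\to\infty}|\dot q(t)|=\infty$. It is \textbf{oscillatory} if in addition $\liminf_{t\to\infty}|\dot q(t)|<\infty$. It is \textbf{recurrent} if its states at some sequence of nodes tending to infinity converge to its initial state.

The first theorem requires no periodicity.

\begin{maintheorem}\label{thm:Unbounded}
Let $\ell$ be a wall such that
\begin{equation}\label{eq:Moving}
\limsup_{t\to\infty}\frac1t\int_0^t|\dot\ell(u)|\,du>0.
\end{equation}
Then almost every orbit is unbounded.
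\end{maintheorem}

By (\ref{eq:Bounds}), condition (\ref{eq:Moving}) is equivalent to $\limsup N^{-1}\sum_{j<N}|s_j|>0$. Some condition of this kind is needed: if $\sum|s_j|$ converges, then all orbits are bounded, by (\ref{eq:Variation}).

By a \textbf{stationary wall} we mean a random wall for which $(L_j,d_j)_{j\in\Z}$ is a stationary ergodic process taking finitely many values, with $L_0\neq L_1$ with positive probability. A non-constant periodic wall is a special case, in which the law is uniform on the finitely many shifts of a periodic sequence. Each shift then has positive probability, so that \textit{an almost sure statement about stationary walls holds for every non-constant periodic wall}.

\begin{maintheorem}\label{thm:Oscillatory}
For a stationary wall, almost surely, almost every orbit is recurrent and oscillatory. In particular, this holds for every non-constant periodic wall, and in that case the returns may be taken at multiples of the period.
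\end{maintheorem}

\begin{maintheorem}\label{thm:Mean}
Consider a stationary wall for which the possible values of $\tau_j$ are rational multiples of one another. Then, almost surely, almost every orbit satisfies
\begin{equation}\label{eq:Density}
\lim_{t\to\infty}\frac1t\,\mathrm{Leb}\{u\in[0,t]\,:\,|\dot q(u)|\leq R\}=0
\qquad\text{for all }R>0,
\end{equation}
and consequently
$$
\lim_{t\to\infty}\frac1t\int_0^t\dot q(u)^2\,du=\infty.
$$
\end{maintheorem}

The hypothesis of theorem C holds whenever all $L_j$ and $d_j$ are rational. It also holds for every sawtooth (\ref{eq:Sawtooth}), since there $\tau_j=D/(4AB)$ for all $j$. This gives the answer for Ulam's own model.

\begin{corollary}\label{cor:Ulam}
For all $0<A<B$ and $D>0$, almost every orbit of the model (\ref{eq:Sawtooth}) is recurrent and oscillatory, and its time-averaged energy tends to infinity.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
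\section{Strip systems and regular domains}\label{sec:Regular}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assemble the maps $\Psi_j$ into a single measure-preserving transformation, allowing the momentum to take values in a torus. We then approximate its invariant sets by functions which vanish near the edges of the strip.

\subsection{Strip systems}

Let $\Omega$ be a closed subset of $([c,1/c]^2)^{\Z}$ with $\sigma\Omega=\Omega$, where $\sigma$ is the left shift. Let $\bP$ be a $\sigma$-invariant Borel probability measure on $\Omega$. For $\omega=(L_j,d_j)_{j\in\Z}$ we abbreviate $L_0,L_1,d_0,s_0,\tau_0$ to $L,L',d,s,\tau$. These are continuous functions of $\omega$.

The momentum will lie in a group $G$, equipped with a homomorphism $\iota:\R\to G$, a group of frequencies $\Gamma\subset\R$, and a pairing $\nu\cdot\theta\in\R/\Z$ between $\nu\in\Gamma$ and $\theta\in G$. There are two cases.
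\begin{enumerate}[(i)]
\item \textit{The real case.} Here $G=\Gamma=\R$, both with Lebesgue measure, $\iota$ is the identity, and $\nu\cdot\theta$ is the product modulo 1.
\item \textit{The toral case.} Here $\Gamma$ is a finitely generated subgroup of $\R$ which contains $\tau(\omega)$ for all $\omega\in\Omega$. We choose a $\Z$-basis $\nu_1,\dots,\nu_m$ of $\Gamma$, and let
$$
G=\R^m/\Z^m,\qquad \iota(p)=(\nu_1p,\dots,\nu_mp),\qquad
\Bigl(\sum n_i\nu_i\Bigr)\cdot\theta=\sum n_i\theta_i .
$$
We give $G$ its Haar probability measure, and $\Gamma$ the counting measure.
\end{enumerate}
In both cases $\nu\cdot\iota(p)\equiv\nu p\pmod 1$. The functions $e^{2\pi i\,\nu\cdot\theta}$ are the characters of $G$, and the Fourier transform is unitary from $L^2(G)$ to $L^2(\Gamma)$.

Let $C=(\R/\Z)\times G$. For each $\omega$ we define two measure-preserving bijections $\alpha_\omega,\beta_\omega:I\times G\to C$ by
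\begin{equation}\label{eq:AlphaBeta}
\begin{aligned}
\alpha_\omega(y,\theta)&=(y,\ \theta-\iota(sLy)),\\
\beta_\omega(y,\theta)&=(y-\tau\cdot J,\ J),\qquad\text{where } J=\theta-\iota(sL'y).
\end{aligned}
\end{equation}
The \textbf{strip system} is the space $M=\Omega\times I\times G$, with the product measure $\mu$, together with the measure-preserving bijection
$$
\Psi:M\to M,\hskip 30pt
\Psi(\omega,y,\theta)=\bigl(\sigma\omega,\ \beta_\omega^{-1}\alpha_\omega(y,\theta)\bigr).
$$
In the real case $\beta_\omega^{-1}\alpha_\omega$ is the map (\ref{eq:Psi_j}) with $j=0$. We regard $\alpha_\omega$ as a chart on the fibre of $M$ over $\omega$, and $\beta_\omega$ as a chart on the fibre over $\sigma\omega$. The fibre of a set $E\subset M$ over $\omega$ is denoted by $E_\omega$.

On the larger space $\Omega\times\R\times G$ we introduce the translations in position and in velocity,
$$
H_u(\omega,y,\theta)=(\omega,\,y+u/L,\,\theta),
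\hskip 30pt
V_u(\omega,y,\theta)=(\omega,\,y,\,\theta+\iota(Lu)),\qquad u\in\R.
$$
Functions on $M$ are extended by zero to this space, and $\|\cdot\|$ denotes the $L^2$ norm. The next lemma says that the two charts represent $H_u$ by the same translation of $C$, but $V_u$ by different ones.

\begin{lemma}\label{lem:Translations}
Let $z,z'\in M$ lie over $\omega$ and $\sigma\omega$, respectively. Then
\begin{equation}\label{eq:V}
\alpha_\omega(V_uz)=\alpha_\omega(z)+(0,\iota(Lu)),\qquad
\beta_\omega(V_uz')=\beta_\omega(z')+(-ud/L,\iota(L'u)).
\end{equation}
If $H_uz\in M$, respectively $H_uz'\in M$, then
\begin{equation}\label{eq:H}
\alpha_\omega(H_uz)=\alpha_\omega(z)+(u/L,-\iota(su)),\qquad
\beta_\omega(H_uz')=\beta_\omega(z')+(u/L,-\iota(su)).
\end{equation}
Consequently, if $n\in\Z$ and $H_u\Psi^iz\in M$ for all $i$ between $0$ and $n$ inclusive, then
\begin{equation}\label{eq:Equivariance}
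\Psi^nH_uz=H_u\Psi^nz.
\end{equation}
\end{lemma}

\begin{proof}
The formulae for $\alpha_\omega$ are immediate. Over $\sigma\omega$, the map $V_u$ adds $\iota(L'u)$ to $J$, and hence adds $-\tau L'u=-ud/L$ to the first component of $\beta_\omega$. The map $H_u$ adds $u/L'$ to $y$ and $-\iota(su)$ to $J$. So it adds $u/L'+\tau su$ to the first component, and this equals $u/L$ by (\ref{eq:Parabolic}). Since $\alpha_\omega(z)=\beta_\omega(\Psi z)$, equation (\ref{eq:H}) gives (\ref{eq:Equivariance}) for $n=1$. The general case follows by induction, forwards or backwards.
\end{proof}

\subsection{Regular domains}

The distance of $z=(\omega,y,\theta)\in M$ from the edge of the strip is
$$
\delta(z)=L\,(\tfrac12-|y|).
$$
If $H_uz\notin M$, then $\delta(z)\leq|u|$. For a time scale $T\geq1$ we define the \textbf{clearance}
$$
r(z)=\inf_{n\in\Z}\Bigl(\frac{|n|}{T}+T\,\delta(\Psi^nz)\Bigr),\qquad z\in M,
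$$
with $r=0$ outside $M$. The sets $\{r\geq\rho\}$, with $\rho>0$, are the \textbf{regular domains}. Their points stay at a distance of order $\rho/T$ or more from the edges, for a time of order $\rho T$.

A measurable set $E\subset M$ is \textbf{invariant} if $\Psi E=E$. It is \textbf{tame} if $\mu(E)<\infty$ and there is a constant $K>0$ such that
\begin{equation}\label{eq:Tame}
\mu(E\cap\{\delta<u\})\leq Ku\qquad\text{for all }u>0.
\end{equation}
In the toral case every measurable set is tame, with $K=2/c$. In the real case every measurable subset of $\{|\theta|\leq R\}$ is tame, with $K=4R/c$.

\begin{lemma}\label{lem:Clearance}
For all $z\in M$ and $u\in\R$ we have
\begin{equation}\label{eq:Lipschitz}
|r(\Psi z)-r(z)|\leq 1/T,\hskip 30pt |r(H_uz)-r(z)|\leq T|u|.
\end{equation}
If $E$ is a tame invariant set and $\rho\geq1/T$, then
\begin{equation}\label{eq:Quadratic}
\mu(E\cap\{r<\rho\})\leq 3K\rho^2.
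\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows by shifting the index $n$.

If $H_uz\notin M$, then $r(H_uz)=0$ and $r(z)\leq T\delta(z)\leq T|u|$, as required. Suppose that $H_uz\in M$, and fix $n\in\Z$. If the hypothesis of (\ref{eq:Equivariance}) holds, then $\delta(\Psi^nz)\leq\delta(\Psi^nH_uz)+|u|$. If it fails, then $\delta(\Psi^iz)\leq|u|$ for some $i$ with $|i|\leq|n|$. In either case
$$
r(z)\leq \frac{|n|}{T}+T\,\delta(\Psi^nH_uz)+T|u|.
$$
Taking the infimum over $n$ gives $r(z)\leq r(H_uz)+T|u|$. Exchanging the roles of the two points completes the proof of (\ref{eq:Lipschitz}).

Finally, if $z\in E$ and $r(z)<\rho$, then $\Psi^nz\in E\cap\{\delta<\rho/T\}$ for some $n$ with $|n|<\rho T$. There are at most $2\rho T+1\leq3\rho T$ such integers, and each accounts for a set of measure at most $K\rho/T$.
\end{proof}

According to this lemma, the clearance behaves like the distance from a finite set in the plane. This suggests a logarithmic cut-off.

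\begin{lemma}\label{lem:Cutoff}
Let $E$ be a tame invariant set. Then there are positive numbers $h_i\to0$, and functions $g_i\to\one_E$ in $L^2(M)$, such that $g_i$ vanishes on $\{\delta\leq h_i\}$ and
$$
\frac1{h_i}\,\|g_i\circ\Psi-g_i\|\;\|g_i\circ H_{h_i}-g_i\|\longrightarrow0.
$$
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ be so small that $\Lambda=\log(1/\varepsilon)\geq1$. Let $T\geq2/\varepsilon^2$, and put $h=\varepsilon^2/(2T)$. We define
$$
\chi(\rho)=\begin{cases}
0&\rho\leq\varepsilon^2\\
\Lambda^{-1}\log(\rho/\varepsilon^2)&\varepsilon^2\leq\rho\leq\varepsilon\\
1&\rho\geq\varepsilon,
\end{cases}
\hskip 30pt
\kappa(\rho)=\begin{cases}
2/(\Lambda\rho)&\varepsilon^2/2\leq\rho<2\varepsilon\\
0&\text{otherwise.}
\end{cases}
$$
Within distance $\varepsilon^2/2$ of $\rho$, the derivative of $\chi$ is at most $\kappa(\rho)$. Hence
\begin{equation}\label{eq:chi}
|\chi(\rho')-\chi(\rho)|\leq\kappa(\rho)\,|\rho'-\rho|
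\qquad\text{whenever }|\rho'-\rho|\leq\varepsilon^2/2.
\end{equation}
The interval $[\varepsilon^2/2,2\varepsilon)$ is covered by at most $5\Lambda$ intervals $[\rho,2\rho)$ with $\rho\geq\varepsilon^2/2$. By (\ref{eq:Quadratic}), each of these contributes at most $48K/\Lambda^2$ to the integral of $\kappa(r)^2$ over $E$. Therefore
\begin{equation}\label{eq:gamma}
\|\kappa(r)\one_E\|\leq\gamma,\qquad\text{where }\gamma=(240K/\Lambda)^{1/2}.
\end{equation}

Let $g=\chi(r)\one_E$. Since $r\leq T\delta$, this function vanishes on $\{\delta\leq h\}$. By (\ref{eq:Quadratic}) we have $\|g-\one_E\|^2\leq3K\varepsilon^2$. The invariance of $E$, together with (\ref{eq:Lipschitz}), (\ref{eq:chi}) and (\ref{eq:gamma}), gives
$$
\|g\circ\Psi-g\|\leq\gamma/T.
$$
Similarly, from the identity
$$
g\circ H_h-g=\one_E\,\bigl(\chi(r\circ H_h)-\chi(r)\bigr)
+\chi(r\circ H_h)\,\bigl(\one_E\circ H_h-\one_E\bigr)
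$$
we obtain $\|g\circ H_h-g\|\leq Th\gamma+\|\one_E\circ H_h-\one_E\|$. Since $Th=\varepsilon^2/2$, it follows that
\begin{equation}\label{eq:Product}
\frac1h\,\|g\circ\Psi-g\|\,\|g\circ H_h-g\|
\leq\gamma^2+\frac{2\gamma}{\varepsilon^2}\,\|\one_E\circ H_h-\one_E\|.
\end{equation}
For fixed $\varepsilon$ the last norm tends to zero as $T\to\infty$, by the continuity of translations in $L^2$ of each fibre and dominated convergence in $\omega$. We choose $T=T(\varepsilon)$ so that it is at most $\varepsilon^2$. The right side of (\ref{eq:Product}) is then at most $\gamma^2+2\gamma$, and it remains to let $\varepsilon\to0$ along a sequence.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of invariant sets}\label{sec:Rigidity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For $g\in L^2(M)$ we take the Fourier transform of each fibre in the chart $\alpha_\omega$:
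$$
\widehat g(\omega,a,\nu)=\int_C g\bigl(\omega,\alpha_\omega^{-1}(y,J)\bigr)\,
e^{-2\pi i(ay+\nu\cdot J)}\,dy\,dJ,\qquad a\in\Z,\quad\nu\in\Gamma.
$$
The integral is understood in the $L^2$ sense when necessary. We write $\widetilde g$ for the transform of $g\circ\Psi$. Thus $\widetilde g(\omega,\cdot,\cdot)$ is the Fourier transform of the restriction of $g$ to the fibre over $\sigma\omega$, in the chart $\beta_\omega$. Both $g\mapsto\widehat g$ and $g\mapsto\widetilde g$ are unitary maps from $L^2(M)$ to $L^2(\Omega\times\Z\times\Gamma)$. In this section, integrals without a stated domain are over $\Omega\times\Z\times\Gamma$.

The frequencies dual to position and velocity are
$$
\xi=\frac aL-s\nu,\hskip 40pt \eta=L\nu.
$$
One step of the dynamics preserves $\xi$, and replaces $\eta$ by
\begin{equation}\label{eq:Drift}
\eta'=L'\nu-\frac{ad}{L}=\eta-\xi d.
\end{equation}
Since $d>0$, the direction in which $\eta$ moves is determined by the sign of $\xi$. The following inequality exploits this monotonicity, in the manner of a positive commutator estimate. For $h>0$ we put
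$$
\xi_h=\frac{1}{\pi h^2}\int_0^h\sin(2\pi u\xi)\,du=\frac{\sin^2(\pi h\xi)}{\pi^2h^2\xi},
\hskip 30pt
W_h=\xi_h\,(\tanh\eta-\tanh\eta'),
$$
with $\xi_h=0$ when $\xi=0$. By (\ref{eq:Drift}), we have $W_h\geq0$.

\begin{proposition}\label{prop:Inequality}
If $g\in L^2(M)$ vanishes on $\{\delta\leq h\}$, then
$$
\int W_h\,|\widehat g|^2\leq\frac{1}{\pi h}\,\|g\circ\Psi-g\|\;\|g\circ H_h-g\|.
$$
\end{proposition}

\begin{proof}
The operators $f\mapsto f\circ V_u$ form a strongly continuous unitary group on $L^2(M)$. We write it as $\exp(2\pi iuX)$, with $X$ self-adjoint, and let $S=\tanh X$. By (\ref{eq:V}) and (\ref{eq:Drift}), our two transforms turn this group into multiplication by $e^{2\pi iu\eta}$ and by $e^{2\pi iu\eta'}$, respectively. Hence
$$
\widehat{Sg}=(\tanh\eta)\,\widehat g,\hskip 40pt \widetilde{Sg}=(\tanh\eta')\,\widetilde g.
$$

Now let $0\leq u\leq h$, and put $g_u=g\circ H_u$. The map $H_{-u}$ carries the set $\{g\neq0\}$ into $M$. So $g_u$ vanishes outside $M$, and by (\ref{eq:H}) it is obtained from $g$, in either chart, by composing with the translation of $C$ by $(u/L,-\iota(su))$. Therefore
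\begin{equation}\label{eq:Multiplier}
\widehat{g_u}=e^{2\pi iu\xi}\,\widehat g,\hskip 40pt \widetilde{g_u}=e^{2\pi iu\xi}\,\widetilde g.
\end{equation}

We compute the imaginary part of the inner product $\langle g_u,Sg\rangle$ with each of the two transforms. Integrating over $0\leq u\leq h$ and dividing by $\pi h^2$, we find
$$
\int\xi_h(\tanh\eta)\,|\widehat g|^2=\int\xi_h(\tanh\eta')\,|\widetilde g|^2 .
$$
Since $|\tanh|\leq1$, the Cauchy--Schwarz inequality now gives
$$
\int W_h|\widehat g|^2
=\int\xi_h(\tanh\eta')\,\bigl(|\widetilde g|^2-|\widehat g|^2\bigr)
\leq\|\widetilde g-\widehat g\|\,\bigl(\|\xi_h\widetilde g\|+\|\xi_h\widehat g\|\bigr).
$$
The first factor equals $\|g\circ\Psi-g\|$. Moreover
$$
|\xi_h|\leq\frac{|\sin(\pi h\xi)|}{\pi h}=\frac{|e^{2\pi ih\xi}-1|}{2\pi h}.
$$
So, by (\ref{eq:Multiplier}), each of the two remaining norms is at most $\|g\circ H_h-g\|/(2\pi h)$.
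\end{proof}

\begin{proposition}\label{prop:Rigidity}
Let $E$ be a tame invariant set of a strip system. Then $\widehat{\one_E}=0$ almost everywhere on the set $\{\xi\neq0\}$.
\end{proposition}

\begin{proof}
Let $g_i$ and $h_i$ be given by lemma \ref{lem:Cutoff}. By proposition \ref{prop:Inequality}, we have $\int W_{h_i}|\widehat{g_i}|^2\to0$. Passing to a subsequence, we may assume that $\widehat{g_i}\to\widehat{\one_E}$ almost everywhere. The non-negative functions $W_{h_i}$ converge pointwise to
$$
W=\xi\,\bigl(\tanh\eta-\tanh(\eta-\xi d)\bigr),
$$
which is positive wherever $\xi\neq0$. Fatou's lemma gives $\int W\,|\widehat{\one_E}|^2=0$, and the result follows.
\end{proof}

Two families of frequencies will be used. Those with $a=0$ and $s\nu\neq0$ show that an invariant set cannot be localised in momentum. Those with $\nu=0$ and $a\neq0$ show that it is uniformly distributed in position, and hence that it has no drift.

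%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded orbits and proof of theorem A}\label{sec:Bounded}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\ell$ satisfy (\ref{eq:Moving}), and suppose that the bounded orbits have positive measure. Then there are $R>0$ and a set of initial states $(y,p)$, of area $b>0$, for which $|p(t_j)|\leq R$ for all $j\geq0$. We pass from the given wall to a strip system by Krylov--Bogolyubov averaging.

Let $\Omega=([c,1/c]^2)^\Z$. Let $\omega^*\in\Omega$ be the sequence $(L_j,d_j)$ of the wall, extended arbitrarily to $j<0$. By (\ref{eq:Moving}) and compactness, there is a sequence $N\to\infty$ along which the averages of the point masses at $\sigma^j\omega^*$, $0\leq j<N$, converge weakly to a measure $\bP$ with $\int|s|\,d\bP>0$. The measure $\bP$ is $\sigma$-invariant, and we consider the corresponding real strip system, writing $p$ for $\theta$. Put
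$$
E^{(n)}=\{z\in M\,:\,|p(\Psi^iz)|\leq R\ \text{ for all }|i|\leq n\},
\hskip 30pt E=\bigcap_{n\geq0}E^{(n)}.
$$
The set $E$ is invariant and tame.

Let $m_n(\omega)$ be the area of the fibre $E^{(n)}_\omega$. We claim that $m_n$ is upper semi-continuous. Indeed, fix $\omega$. For almost every $(y,p)$, the points $\Psi^i(\omega,y,p)$ with $|i|\leq n$ avoid the edge $y=-1/2$, and so they vary continuously with the sequence at $\omega$. If such a point $(y,p)$ is outside $E^{(n)}_\omega$, then it is outside all nearby fibres of $E^{(n)}$ too. As all these fibres lie in $I\times[-R,R]$, the claim follows from the reverse Fatou lemma.

The strip maps preserve area, so $m_n(\sigma^j\omega^*)\geq b$ for all $j\geq n$. Hence the closed set $\{m_n\geq b\}$ has full $\bP$-measure. Letting $n\to\infty$, we see that $E_\omega$ has area at least $b$ for almost every $\omega$.

On the other hand, we apply proposition \ref{prop:Rigidity} with $a=0$, for which $\xi=-s\nu$. For almost every $\omega$ with $s\neq0$, the function
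$$
\nu\mapsto\int_{E_\omega}e^{-2\pi i\nu(p-sLy)}\,dy\,dp
$$
vanishes almost everywhere. This function is continuous, and its value at $\nu=0$ is the area of $E_\omega$, which is therefore zero. Since $\bP(s\neq0)>0$, we have a contradiction, and theorem A is proved. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lattice structure and proof of theorems B and C}\label{sec:Lattice}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section we fix a stationary wall, with law $\bP$, and we let $\Omega$ be the support of $\bP$. We denote the real strip system by $(M,\mu,\Psi)$.

The function $\tau$ takes finitely many values on $\Omega$. So any finitely generated group $\Gamma\subset\R$ containing them defines a toral strip system, which we denote by $(\bar M,\bar\mu,\bar\Psi)$. By (\ref{eq:AlphaBeta}), the projection
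$$
\Pi:M\to\bar M,\hskip 30pt \Pi(\omega,y,p)=(\omega,y,\iota(p))
$$
satisfies $\Pi\circ\Psi=\bar\Psi\circ\Pi$. In other words, the successive positions of the particle depend on its momentum only through the class of the vector $(\nu_1p,\dots,\nu_mp)$ modulo the lattice $\Z^m$.

The same is true of the changes in momentum. For $z=(\omega,y,\theta)\in\bar M$, let $y'$ be the position co-ordinate of $\bar\Psi z$, and put
$$
\Delta(z)=s\,(L'y'-Ly),\hskip 30pt \Delta_N=\sum_{n=0}^{N-1}\Delta\circ\bar\Psi^n.
$$
Then $|\Delta|\leq c^{-3}$, and (\ref{eq:Psi_j}) gives
\begin{equation}\label{eq:Cocycle}
p(\Psi^Nz)-p(z)=\Delta_N(\Pi z),\qquad z\in M.
\end{equation}
For theorem B, we take $\Gamma$ to be the group generated by the values of $\tau$.

\begin{lemma}\label{lem:NoDrift}
As $N\to\infty$, we have $\int|\Delta_N|\,d\bar\mu=o(N)$.
\end{lemma}

\begin{proof}
Let $E\subset\bar M$ be invariant. By proposition \ref{prop:Rigidity} with $\nu=0$, for almost every $\omega$ we have
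$$
\int_{E_\omega}e^{-2\pi iay}\,dy\,d\theta=0\qquad\text{for all }a\neq0.
$$
Thus the measure of $\{\theta:(y,\theta)\in E_\omega\}$ is almost everywhere independent of $y$, and $\int_{E_\omega}y\,dy\,d\theta=0$. Since $\bar\Psi$ carries $E_\omega$ onto $E_{\sigma\omega}$ and preserves the measure on the fibres,
$$
\int_{E_\omega}\Delta\,dy\,d\theta
=sL'\int_{E_{\sigma\omega}}y\,dy\,d\theta-sL\int_{E_\omega}y\,dy\,d\theta=0
$$
for almost every $\omega$. So $\Delta$ has zero integral over every invariant set, and its conditional expectation with respect to the invariant $\sigma$-algebra vanishes. By the mean ergodic theorem, $\Delta_N/N\to0$ in $L^2(\bar\mu)$, and hence in $L^1(\bar\mu)$.
\end{proof}

For a cocycle over a probability space, zero drift implies recurrence by a theorem of Atkinson \cite{Atkinson}; compare \cite{DeSimoiDolgopyat}. This does not suffice here, because $\Pi(M)$ is a null subset of $\bar M$ when $m>1$. We estimate instead the flux through levels of high energy, which can be transferred from the torus by equidistribution. Arguments that bound the escaping set by the measure of a region it must cross also appear in \cite{Dolgopyat,KunzeOrtega}. Let
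$$
U_R=\{z\in M:|p(z)|\leq R\},\hskip 30pt
\phi_N(R)=\mu\{z\in U_R\,:\,\Psi^Nz\notin U_R\}.
$$

\begin{lemma}\label{lem:Flux}
For every $N\geq1$, we have
$\ \liminf_{R\to\infty}\phi_N(R)\leq2\int|\Delta_N|\,d\bar\mu$.
\end{lemma}

\begin{proof}
A point $z$ is counted by $\phi_N(u)$ precisely when $|p(z)|\leq u<|p(\Psi^Nz)|$. By (\ref{eq:Cocycle}) and Fubini's theorem,
\begin{equation}\label{eq:MeanFlux}
\frac1R\int_0^R\phi_N(u)\,du\leq\frac1R\int_{U_R}|\Delta_N\circ\Pi|\,d\mu.
\end{equation}
For $\nu\in\Gamma\setminus\{0\}$, the mean of $e^{2\pi i\nu p}$ over $[-R,R]$ tends to zero as $R\to\infty$. By Weyl's criterion, the image under $(y,p)\mapsto(y,\iota(p))$ of normalised area on $I\times[-R,R]$ converges weakly to Haar measure on $(\R/\Z)\times G$.

For fixed $\omega$, the function $\Delta_N(\omega,\cdot,\cdot)$ is bounded. It is continuous at every point whose iterates of order $0,\dots,N$ avoid the edge $y=-1/2$, and hence almost everywhere. So its averages converge to its integral, and the same holds for its modulus. By bounded convergence in $\omega$, the right side of (\ref{eq:MeanFlux}) tends to $2\int|\Delta_N|\,d\bar\mu$, which proves the lemma.
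\end{proof}

\medskip
\noindent{\sc Proof of theorem B.}\quad
Call a measurable set $F\subset M$ \textit{wandering} if the sets $\Psi^nF$, $n\in\Z$, are pairwise disjoint. We first show that every wandering set is null. We may assume that $p$ is bounded on $F$.

Fix $N\geq1$, and let $F_N=F\cup\Psi F\cup\dots\cup\Psi^{N-1}F$. This set has measure $N\mu(F)$, its images under the powers of $\Psi^N$ are pairwise disjoint, and it lies in $U_R$ for all large $R$. Since $\mu(U_R)$ is finite, almost every point of $F_N$ eventually leaves $U_R$ under iteration of $\Psi^N$. For $i\geq0$, let $F_{N,i}$ be the set of points of $F_N$ which first do so at step $i+1$. The sets $\Psi^{Ni}F_{N,i}$ are pairwise disjoint, and they are contained in $\{z\in U_R:\Psi^Nz\notin U_R\}$. Hence
$$
N\mu(F)=\sum_{i\geq0}\mu(F_{N,i})\leq\phi_N(R)\qquad\text{for all large }R.
$$
Lemmas \ref{lem:NoDrift} and \ref{lem:Flux} now give $N\mu(F)=o(N)$, so that $\mu(F)=0$.

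For any measurable $O\subset M$, the points of $O$ which never return to $O$ form a wandering set. Those which return only finitely often lie in its pre-images. So almost every point of $O$ returns infinitely often. Letting $O$ range over a countable base of $M$, we conclude that almost every $z\in M$ is a limit point of its forward orbit. By Fubini's theorem, almost surely, almost every orbit is recurrent. For a periodic wall the set $\Omega$ is finite, so all sufficiently close returns have $\sigma^n\omega=\omega$, and they occur at multiples of the period.

Finally, by the ergodic theorem, $N^{-1}\sum_{j<N}|s_j|$ converges almost surely to $\int|s|\,d\bP>0$. So theorem A applies, and almost every orbit is unbounded. An orbit which is recurrent and unbounded is oscillatory. \qed

\medskip

When the values of $\tau$ are commensurable, the strip map commutes with a lattice of translations of the momentum itself. We use a sequence of sublattices, of increasing index, to strengthen theorem A.

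\begin{lemma}\label{lem:NoFinite}
Under the hypothesis of theorem C, every invariant set $E\subset M$ of finite measure is null.
\end{lemma}

\begin{proof}
Choose $\tau_*>0$ such that all values of $\tau$ lie in $\tau_*\Z$. For $N\geq1$, consider the toral system with
$$
\Gamma=\nu\Z,\qquad \nu=\tau_*/N,\qquad G=\R/\Z,\qquad\iota(p)=\nu p .
$$
For $z\in\bar M$, let $f(z)$ be the number of points in $E\cap\Pi^{-1}(z)$. Since $\Psi$ maps $\Pi^{-1}(z)$ bijectively onto $\Pi^{-1}(\bar\Psi z)$, the function $f$ is invariant. Its integral is $\nu\mu(E)<\infty$. Thus $f$ is the sum, in $L^1$, of the indicators of the invariant sets $\{f\geq i\}$, $i\geq1$.

We apply proposition \ref{prop:Rigidity} to each of these sets, at the frequency $(0,\nu)$, and sum over $i$. Unfolding the resulting integral, we obtain
$$
\int_{E_\omega}\exp\Bigl(-2\pi i\,\frac{\tau_*}{N}\,(p-sLy)\Bigr)\,dy\,dp=0
$$
for almost every $\omega$ with $s\neq0$. Letting $N\to\infty$, we find by dominated convergence that $E_\omega$ has zero area for almost every such $\omega$. The area of $E_\omega$ is a $\sigma$-invariant function of $\omega$, the measure $\bP$ is ergodic, and $\bP(s\neq0)>0$. Hence $\mu(E)=0$.
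\end{proof}

\medskip
\noindent{\sc Proof of theorem C.}\quad
Birkhoff's theorem for $\sigma$-finite measures \cite[theorem 1.14]{Walters} states that the ergodic averages of an integrable function converge almost everywhere to an integrable invariant function. Let $f\geq0$ be this limit for the indicator of $U_{R'}$, where $R'$ is a positive integer. For $\varepsilon>0$, the set $\{f>\varepsilon\}$ has finite measure and is invariant up to a null set, so it is null by lemma \ref{lem:NoFinite}. Thus $f=0$ almost everywhere. It follows that, almost surely and for almost every orbit, the set
$$
\{j\geq0\,:\,|p(t_j)|\leq R'\}
$$
has density zero for every $R'$.

If $|\dot q|\leq R$ at some time in $[t_j,t_{j+1}]$, then $|p(t_j)|\leq R/c+c^{-3}$, by (\ref{eq:Variation}). Since the lengths of these intervals lie between $c$ and $1/c$, we obtain (\ref{eq:Density}). Consequently the lower limit of the time average of $\dot q^2$ is at least $R^2$, for every $R$. This completes the proof. \qed

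\end{document}
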